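\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\CH{\mathcal H}
\def\CD{\mathcal D}
\def\CL{\mathcal L}
\def\CN{\mathcal N}
\def\dd{\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Explicit starting pairs for the linear homotopy\thanks{Mathematics Subject Classification: 65H10 (Primary), 65H20, 65Y20.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The condition metric was introduced in order to find homotopy paths along which polynomial systems can be solved quickly. We show that straight segments issued from an explicit system are such paths. For every list of degrees, the segment from a scaled total degree system to a random system can be followed by a deterministic, certified algorithm whose average number of Newton steps is polynomial in the number $n$ of equations and the largest degree $D$ (Theorem~\ref{th-1}). For equal degrees one may use the classical homotopy from $x_i^D-x_0^D$. This is a deterministic solution of Smale's 17th problem whose cost is quasi-linear in the input size as $\min(n,D)\to\infty$.

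We also use elementary symmetric functions to construct starting pairs whose average condition length is polynomial in the input size, when the number of distinct degrees is bounded or when $n/D$ is bounded (Theorem~\ref{th-2}).
\end{abstract}

\section{Introduction}

Fix an integer $n\ge1$ and positive degrees $d_1,\dots,d_n$ with $D=\max d_i\ge2$. Let $\CH$ be the space of systems $F=(F_1,\dots,F_n)$, where $F_i$ is a complex homogeneous polynomial of degree $d_i$ in $x_0,\dots,x_n$. The {\bf input size} and the {\bf B\'ezout number} are
\[
N=\dim\CH=\sum_i\binom{n+d_i}{n},\qquad \CD=d_1\cdots d_n .
\]
We give $\CH$ the Weyl inner product, for which monomials are orthogonal and $\|x^\alpha\|^2=\alpha!/|\alpha|!$. Averages are taken over a system $f$ with the Gaussian density $\pi^{-N}e^{-\|f\|^2}$. The letter $C$ denotes absolute constants.

Points of $\P^n$ are represented by unit vectors, and $\dist(x,y)=\arccos|\langle x,y\rangle|$. Write $J(F,z)$ for the restriction of the derivative $\dd F(z)$ to $z^\perp$. A zero $\zeta$ of $F$ is {\bf regular} when $J(F,\zeta)$ is invertible. The projective Newton operator is
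\[
\CN_F(z)=z-J(F,z)^{-1}F(z),
\]
and $z$ is an {\bf approximate zero} of $F$ associated with $\zeta$ when $\dist(\CN_F^k(z),\zeta)\le2^{1-2^k}\dist(z,\zeta)$ for all $k\ge0$.

A {\bf starting pair} $(g,\zeta)$ is a system together with one of its regular zeros. The {\bf linear homotopy} from $g$ to $f$ is
\[
F_t=(1-t)g+tf,\qquad 0\le t\le1 .
\]
The systems having a non-regular zero form a proper complex subvariety of $\CH$, which has real codimension at least two. For almost every $f$ the segment avoids it for $0<t\le1$. Then $\zeta$ continues uniquely to a path $\zeta_t$ of regular zeros of $F_t$, and distinct regular zeros of $g$ give distinct zeros of $F_t$ at every time.

We are looking for a starting pair, given by a formula, from which this path is cheap to follow. Operations are counted in the real number model with square roots.

\begin{theorem}\label{th-1}
Let $\nu=\sqrt{(n+1)D}$ and
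\begin{equation}\label{pair-A}
g_i=(\nu x_i)^{d_i}-x_0^{d_i},\qquad \zeta=(\nu:1:\dots:1).
\end{equation}
There is a deterministic algorithm which, for almost every $f$, computes times $0=t_0<\dots<t_K=1$ and points $z_0=\zeta$, $z_k=\CN_{F_{t_k}}(z_{k-1})$, such that $z_k$ is an approximate zero of $F_{t_k}$ associated with $\zeta_{t_k}$. Each step costs $O((n+D)DN)$ operations, and
\[
\E\,K\le Cn^4D^4\log^2(nD).
\]
If all the degrees are equal, the same holds, with $\E\,K\le Cn^4D^2\log^2(nD)$, for the classical pair
\begin{equation}\label{pair-B}
g_i=(n+1)^{D/2}\,(x_i^D-x_0^D),\qquad \zeta=(1:\dots:1).
\end{equation}
\end{theorem}

The scalar factor in \eqref{pair-B} only changes the parametrization of the path. The average total cost is polynomial in $N$ for all degrees, and it is $N^{1+o(1)}$ as $\min(n,D)\to\infty$. The theorem holds for each of the $\CD$ zeros of $g$, so all the zeros of $f$ are found at $\CD$ times this cost.

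The usual measure of the difficulty of a path is its {\bf condition length}
\[
L_\kappa=\int_0^1\mu(F_t,\zeta_t)\,\|(\dot F_t,\dot\zeta_t)\|\,dt,\qquad
\mu(F,z)=\|F\|\,\big\|J(F,z)^{-1}\diag(\sqrt{d_i})\big\|,
\]
where velocities are measured in $\P(\CH)\times\P^n$. Put $\CL(g,\zeta)=\E\,L_\kappa$. Finding explicit pairs for which this average is polynomial in $N$ is the problem of good starting points of \cite[Section 5]{survey}. The pairs of Theorem~\ref{th-1} are very badly conditioned, and our steps are not governed by $\mu$. For the condition length we therefore use other systems.

\begin{theorem}\label{th-2}
Let $s$ be the number of distinct values among $d_1,\dots,d_n$. The explicit starting pair constructed in Section~\ref{sec-6} satisfies
\[
\CL(g,\zeta)\le Cn^3D^3N^6\min\big(N^{2s-2},e^n\big).
\]
In particular $\CL(g,\zeta)\le Cn^3D^3N^6$ for equal degrees. The bound is polynomial in $N$ whenever $s$ is bounded or $n/D$ is bounded.
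\end{theorem}

Shub and Smale \cite{bez5} showed by averaging that efficient starting pairs exist, and conjectured that $x_0^{d_i-1}x_i$ with the zero $(1:0:\dots:0)$ is one. The lack of a construction led to Smale's 17th problem \cite{smale}. Beltr\'an and Pardo \cite{BP} drew the pair at random. B\"urgisser and Cucker \cite{BC} analyzed the total degree system $x_i^{d_i}-x_0^{d_i}$ and obtained a bound polynomial in $N$ and $n^D$. With \cite{ABBCS}, this gives explicit pairs of polynomial average cost when $D\le n^{1-\varepsilon}$ or $D\ge n^{1+\varepsilon}$. In between it gives $N^{O(\log\log N)}$, even for equal degrees. Beltr\'an and Leykin \cite{BL} conjectured from experiments that the total degree pair is efficient. Theorem~\ref{th-1} shows that for equal degrees it is, with a step size rule different from theirs.

Lairez \cite{L1} gave the first deterministic polynomial algorithm, of average cost $O(nD^{3/2}N^2)$. It has no fixed starting pair, but builds one from the low order digits of the input. His quasi-linear algorithm \cite{L2} takes $O(n^4D^2)$ steps on average; it is randomized and moves the equations by unitary transformations. Cucker, Erg\"ur and Tonelli-Cueto \cite{CET} obtained a number of steps polynomial in $n$ and $D$ for the linear homotopy from a random pair, with step sizes that involve the supremum norm of the system. Theorem~\ref{th-1} obtains such a number of steps from a fixed pair, with steps that are cheap to compute.

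Two questions remain open. We do not settle the conjecture of Shub and Smale on their particular pair. And for the condition length, Theorem~\ref{th-2} together with \cite{BC} leaves out the lists with unboundedly many distinct degrees in the range $n^{1-o(1)}\le D=o(n)$. Theorem~\ref{th-1} has no such exception.

\bigskip
\noindent{\bf Motivation:}
Shub \cite{bez6} proved that $O(D^{3/2}L_\kappa)$ Newton steps suffice to follow a path. Beltr\'an and Shub \cite{bez7} then exhibited very short paths, whose description requires the zero one is trying to compute. Beltr\'an, Dedieu, Malajovich and Shub \cite{BDMS} studied the geodesics of the condition metric in order to learn how good paths should be chosen. They proved that, for matrices, the condition number is log-convex along geodesics, and they left the nonlinear problem for later work.

We approach that problem from the starting point of the path. It turns out that the start system need not be optimally conditioned. It should have enough symmetries to make one path representative of all paths, and it should not be large at the points which the paths can reach.

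\bigskip
\noindent{\bf Outline of the paper}

In {\bf Section 2} we replace the Weyl norm by a norm that only sees a small neighborhood of the current point, and we describe the algorithm. The use of Taylor coefficients at the current point comes from \cite{L2}, and the analysis of the steps follows the pattern of \cite{bez6,BC}.

In {\bf Section 3} we average the inverse of the derivative over all the zeros, and use symmetries to pass to a single path. This use of symmetries is due to B\"urgisser and Cucker \cite{BC}.

In {\bf Section 4} we show that a total degree system, although enormous on most of the sphere, has moderate local norm at every point where its value is moderate. This is what removes the factor $n^D$. Theorem~\ref{th-1} is proved in {\bf Section 5}.

In {\bf Section 6} we replace roots of unity by permutations of the variables and prove Theorem~\ref{th-2}. An appendix contains a standard estimate for the supremum norm.

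\section{Local norms and path following}\label{sec-2}

Throughout this section we fix a radius $0<r\le1/D$ and put $A=80/r^2$.

\subsection{The local norm}

\begin{definition}
Let $F\in\CH$ and $z\in\C^{n+1}$, and expand $F(z+w)=\sum_\alpha c_\alpha w^\alpha$ with $c_\alpha\in\C^n$. The {\bf local norm} of $F$ at $z$ is
\[
\|F\|_z=\Big(\sum_\alpha\|c_\alpha\|^2r^{2|\alpha|}\Big)^{1/2}.
\]
\end{definition}

It does not change when $z$ is multiplied by a scalar of modulus one, so it makes sense on $\P^n$. By Parseval's identity,
\begin{equation}\label{eq-parseval}
\|F(z)\|\le\|F\|_z\le\max_{|w_0|=\dots=|w_n|=r}\|F(z+w)\|.
\end{equation}
We also use the norm $\|F\|_\infty=\max_{\|z\|=1}\|F(z)\|$. For a unit vector $z$, evaluation at $z$ is the Weyl product with the unit polynomial $\langle\cdot,z\rangle^{d_i}$. Hence $\|F\|_\infty\le\|F\|$.

\begin{lemma}\label{lem-norm}
\begin{enumerate}
\item If $\|x-z\|\le r/4$, then $\|\dd F(x)\|$ and $\|\dd^2F(x)\|$ are at most $A\|F\|_z$.
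\item For all $x$ and $z$, $\|F\|_x\le e^{D\|x-z\|/r}\|F\|_z$.
\item If $\|z\|=1$ and $r\le1/(D\sqrt{n+1})$, then $\|F\|_z\le e\|F\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\|w\|\le r/2$, the Cauchy--Schwarz inequality gives
\[
\|F(z+w)\|^2\le\|F\|_z^2\prod_j\big(1-|w_j|^2/r^2\big)^{-1}\le\tfrac43\|F\|_z^2 .
\]
The first assertion follows from Cauchy's estimates at $x$, on discs of radius $r/4$ for $\dd F$ and on bidiscs of radii $r/8$ for $\dd^2F$.

Since $\sum_j\alpha_j^2\le D^2$, we have $\sum_j\|\partial_jF\|_z^2\le(D/r)^2\|F\|_z^2$. The derivative of $F$ in any unit direction therefore has local norm at most $(D/r)\|F\|_z$. Integrating along the segment from $z$ to $x$ gives the second assertion.

The third follows from \eqref{eq-parseval}, because $\|z+w\|\le1+1/D$ there, and $\|F(x)\|\le\max(1,\|x\|)^D\|F\|_\infty$ for every $x$.
\end{proof}

\subsection{Newton's method}

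For $F,h\in\CH$ and $z\in\P^n$ let
\begin{gather*}
\eta(F,z)=\|J(F,z)^{-1}\|_{\rm Frob},\qquad
\Gamma(F,z)=A\big(1+\eta(F,z)\|F\|_z\big),\\
\omega(F,z;h)=\Gamma(F,z)\,\eta(F,z)\,\|h\|_z ,
\end{gather*}
where $\|\cdot\|_{\rm Frob}$ is the Frobenius norm, and $\eta=\infty$ if $J$ is singular.

\begin{lemma}\label{lem-stable}
Let $\eta=\eta(F,z)$ be finite and $\Gamma=\Gamma(F,z)$. Suppose that
\[
\Gamma\dist(z,\tilde z)\le\tfrac1{20},\qquad \Gamma\eta\,\|\tilde F-F\|_z\le\tfrac1{20}.
\]
Then the ratios $\eta(\tilde F,\tilde z)/\eta$, $\ \Gamma(\tilde F,\tilde z)/\Gamma$ and $\|h\|_{\tilde z}/\|h\|_z$, for $h\ne0$, lie between $4/5$ and $5/4$.
\end{lemma}

\begin{proof}
Put $\delta=\dist(z,\tilde z)$, so that $\delta\le r^2/1600$. Choose the representatives with $\langle\tilde z,z\rangle\ge0$. There is a unitary $U$ with $Uz=\tilde z$ and $\|U-I\|\le\delta$, and it maps $z^\perp$ onto $\tilde z^\perp$. By Lemma~\ref{lem-norm}(1),
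\[
\|\dd\tilde F(\tilde z)U-\dd F(z)\|\le A\|\tilde F-F\|_z+2A\|F\|_z\,\delta\le\frac{3}{20\,\eta}.
\]
The identity $X^{-1}-Y^{-1}=X^{-1}(Y-X)Y^{-1}$ shows that $X\mapsto1/\|X^{-1}\|_{\rm Frob}$, extended by zero to singular matrices, is $1$-Lipschitz for the operator norm. Thus $|\eta/\eta(\tilde F,\tilde z)-1|\le3/20$.

By Lemma~\ref{lem-norm}(2), local norms at $z$ and $\tilde z$ differ by a factor at most $e^{1/1600}$. Finally $\eta\|\tilde F-F\|_z\le1/1600$. These three estimates give the claim for $\Gamma$.
\end{proof}

\begin{lemma}\label{lem-newton}
Let $\zeta$ be a regular zero of $F$, $\Gamma=\Gamma(F,\zeta)$ and $\delta=\dist(z,\zeta)$. If $\Gamma\delta\le1/20$, then $\dist(\CN_F(z),\zeta)\le\Gamma\delta^2$, and $z$ is an approximate zero of $F$ associated with $\zeta$.
\end{lemma}

\begin{proof}
Choose representatives with $\langle\zeta,z\rangle=\cos\delta$, and let $y=\zeta/\cos\delta$. Then $F(y)=0$, $y-z\in z^\perp$ and $\|y-z\|=\tan\delta$. Both $y$ and $z$ are within $\delta\le r^2/1600$ of $\zeta$. By Taylor's formula and Lemma~\ref{lem-norm}(1),
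\[
0=F(z)+J(F,z)(y-z)+\rho,\qquad\|\rho\|\le\tfrac12A\|F\|_\zeta\tan^2\delta .
\]
So $\CN_F(z)-y=J(F,z)^{-1}\rho$, which has norm at most $\frac58\Gamma\tan^2\delta$ by Lemma~\ref{lem-stable}. As $\|y\|\ge1$, this also bounds the sine of $\dist(\CN_F(z),\zeta)$. The distance is therefore at most $\frac{5\pi}{16}\Gamma\tan^2\delta\le\Gamma\delta^2$. Iterating this inequality proves the last assertion.
\end{proof}

\subsection{The algorithm}

\begin{lemma}\label{lem-step}
Let $\zeta_\tau$, $0\le\tau\le\tau_1$, be a continuous path of regular zeros of $F+\tau h$. Suppose that $\eta(F,z)$ is finite and
\[
\Gamma(F,z)\dist(z,\zeta_0)\le\tfrac1{100},\qquad\tau_1\,\omega(F,z;h)\le\tfrac1{200}.
\]
Then, for all $\tau\in[0,\tau_1]$, we have $\Gamma(F,z)\dist(z,\zeta_\tau)\le1/50$, and Lemma~\ref{lem-stable} applies to $(\tilde F,\tilde z)=(F+\tau h,\zeta_\tau)$.
\end{lemma}

\begin{proof}
The second hypothesis of Lemma~\ref{lem-stable} holds for all $\tau\le\tau_1$. As long as the first one holds too,
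\[
\|\dot\zeta_\tau\|=\|J(F+\tau h,\zeta_\tau)^{-1}h(\zeta_\tau)\|\le\big(\tfrac54\big)^2\eta(F,z)\|h\|_z .
\]
Hence $\Gamma(F,z)\dist(z,\zeta_\tau)\le\frac1{100}+2\tau\,\omega(F,z;h)\le\frac1{50}$. By continuity, the first hypothesis never fails.
\end{proof}

Given a starting pair $(g,\zeta)$ and $f\neq g$, the algorithm sets $t_0=0$ and $z_0=\zeta$. While $t_k<1$, it computes
\begin{equation}\label{algorithm}
t_{k+1}=\min\Big(1,\ t_k+\frac1{200\,\omega(F_{t_k},z_k;f-g)}\Big),\qquad z_{k+1}=\CN_{F_{t_{k+1}}}(z_k),
\end{equation}
and normalizes $z_{k+1}$.

\begin{proposition}\label{prop-steps}
Assume that $\zeta$ continues to regular zeros $\zeta_t$ for $0\le t\le1$. Then each $z_k$ is an approximate zero of $F_{t_k}$ associated with $\zeta_{t_k}$, and the algorithm stops after
\[
K\le1+400\int_0^1\omega(F_t,\zeta_t;f-g)\,dt
\]
steps. Each step costs $O((n+D)DN)$ operations.
\end{proposition}

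\begin{proof}
We prove by induction that $\Gamma_k=\Gamma(F_{t_k},z_k)$ is finite and that $\Gamma_k\dist(z_k,\zeta_{t_k})\le1/100$. This is clear for $k=0$. Assume it for $k$, and put $\Gamma'=\Gamma(F_{t_{k+1}},\zeta_{t_{k+1}})$. Lemma~\ref{lem-step} gives $\Gamma'\dist(z_k,\zeta_{t_{k+1}})\le\frac54\cdot\frac1{50}=\frac1{40}$. By Lemma~\ref{lem-newton},
\[
\Gamma'\dist(z_{k+1},\zeta_{t_{k+1}})\le\tfrac1{1600}.
\]
So $z_{k+1}$ is an approximate zero. Lemma~\ref{lem-stable} gives $\Gamma_{k+1}\le\frac54\Gamma'$, which completes the induction.

For $t_k\le t\le t_{k+1}$, Lemma~\ref{lem-step} also gives
\[
\omega(F_t,\zeta_t;f-g)\ge(4/5)^3\,\omega(F_{t_k},z_k;f-g).
\]
Thus every step except the last contributes at least $1/400$ to the integral.

The Taylor expansions of $f$ and $g$ at $z_k$ have at most $N(1+D/(n+1))$ coefficients each. They are obtained by translating one variable at a time, with $O(D)$ operations per coefficient and per variable. The remaining linear algebra costs $O(n^3)$, and $n^3\le nN$.
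\end{proof}

\section{Averages and symmetries}\label{sec-3}

In this section $\|\cdot\|_*$ is either the Weyl norm or $\|\cdot\|_\infty$. We fix $c\ge1$ and $1\le p\le4$, and put
\[
W=c+\|f\|_*,\qquad\sigma=\sum_i\frac1{d_i}.
\]
Notice that $n/D\le\sigma\le n$.

\subsection{The sum over all the zeros}

Without the weight $W^p$, estimates of the following kind are in \cite{BC} and \cite[Theorem 2]{ABBCS}. We include a proof because the weight is not independent of the zeros.

\begin{proposition}\label{prop-all}
Let $G\in\CH$ and $t>0$ be fixed, and let $F=G+tf$. Then
\[
\E\sum_{F(z)=0}W^p\,\eta(F,z)^2\le\frac{16\,\CD\,\sigma}{t^2}\;\E\,W^p .
\]
\end{proposition}

\begin{proof}
We have $\eta(F,z)^2=\sum_i\|J(F,z)^{-1}e_i\|^2$. Fix $i$, and denote by $\E_i$ the expectation over $f_i$ with the other equations fixed. Almost surely the $F_j$, $j\ne i$, meet transversally along a smooth curve $Y\subset\P^n$ of degree $\CD/d_i$. (If $n=1$, then $Y=\P^1$.) By Wirtinger's formula its area is $\pi\CD/d_i$. Let $v\in z^\perp$ be a unit tangent vector to $Y$ at $z$. At a regular zero of $F$,
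\[
\|J(F,z)^{-1}e_i\|=1/|\dd F_i(z)v| .
\]

The variable $F_i(z)$ is complex Gaussian with mean $G_i(z)$ and variance $t^2$. Put $u=u(z)=|G_i(z)|/t$. Rice's formula, which here is the coarea formula for the two projections of the incidence manifold $\{(f_i,z):z\in Y,\ F_i(z)=0\}$ (see \cite[Section 13.2]{BCSS}), states that for every measurable $\Psi\ge0$
\[
\E_i\sum_z\Psi(f_i,z)=\int_Y\E_i\Big[\Psi(f_i,z)\,|\dd F_i(z)v|^2\ \Big|\ F_i(z)=0\Big]\frac{e^{-u^2}}{\pi t^2}\,dz .
\]
The sum runs over the simple zeros of $F_i$ on $Y$. With $\Psi=W^p/|\dd F_i(z)v|^2$ we get
\begin{equation}\label{eq-rice}
\E_i\sum_{F(z)=0}W^p\|J(F,z)^{-1}e_i\|^2\le\frac1{\pi t^2}\int_Y\E_i\big[W^p\mid F_i(z)=0\big]\,e^{-u^2}\,dz .
\end{equation}

Let $k_z$ be the unit system whose $i$-th equation is $\langle\cdot,z\rangle^{d_i}$ and whose other equations vanish. Let $f^\perp$ be the projection of $f$ onto $k_z^\perp$. Under the condition $F_i(z)=0$, the system $f$ is distributed as $f^\perp+bk_z$ with $|b|=u$. Without the condition, the component of $f$ along $k_z$ is centered and independent of $f^\perp$, so Jensen's inequality gives $\E_i(c+\|f^\perp\|_*)^p\le\E_iW^p$. Since $\|k_z\|_*\le1$ and $u^pe^{-u^2}\le1\le W$, the integrand in \eqref{eq-rice} is at most
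\[
2^{p-1}\big(\E_iW^p+u^p\big)e^{-u^2}\le16\,\E_iW^p .
\]
It remains to multiply by the area of $Y$, average over the other equations, and sum over $i$.
\end{proof}

\subsection{From all the zeros to one path}

\begin{definition}
A {\bf symmetry} of $g\in\CH$ is a pair $(U,P)$ of unitary matrices of sizes $n+1$ and $n$, with $P_{ij}=0$ whenever $d_i\ne d_j$, such that $P\,(g\circ U^{-1})=g$. The {\bf orbit} of a regular zero $\zeta$ of $g$ is the set of the points $U\zeta\in\P^n$. The {\bf defect} $\Delta$ of $(g,\zeta)$ is $\CD$ divided by the number of points in the orbit.
\end{definition}

The orbit consists of regular zeros of $g$, so $\Delta\ge1$.

\begin{proposition}\label{prop-one}
Let $(g,\zeta)$ be a starting pair of defect $\Delta$. Fix $a\ge0$ and $t>0$, and let $z(f)=\zeta_{t/(a+t)}$ be the zero of $F=ag+tf$ obtained by continuing $\zeta$. Then
\[
\E\big[W^p\,\eta(F,z(f))^2\big]\le\frac{16\,\Delta\,\sigma}{t^2}\;\E\,W^p .
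\]
\end{proposition}

\begin{proof}
For a symmetry $(U,P)$, the map $Tf=P\,(f\circ U^{-1})$ is a unitary transformation of $\CH$. It fixes $g$, preserves $W$ and the Gaussian measure, and satisfies $\eta(TF,Uz)=\eta(F,z)$. The continuation of $U\zeta$ towards $Tf$ is the image under $U$ of the continuation of $\zeta$ towards $f$. Hence the expectation in the statement is the same for all the points of the orbit. These $\CD/\Delta$ points continue to distinct zeros of $F$, so the sum of their expectations is bounded by Proposition~\ref{prop-all}.
\end{proof}

\section{Total degree systems}\label{sec-4}

We treat the two pairs of Theorem~\ref{th-1} together, by writing
\[
g_i=(\nu x_i)^{d_i}-(\lambda x_0)^{d_i}.
\]
In case \eqref{pair-A}, $\lambda=1$ and $\nu=\sqrt{(n+1)D}$. In case \eqref{pair-B}, all the degrees are equal and $\lambda=\nu=\sqrt{n+1}$. In this section and the next one we take
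\[
r=\frac1{D\nu},\qquad\text{so that}\qquad A=80D^2\nu^2 .
\]
Multiplying each $x_i$, $i\ge1$, by a $d_i$-th root of unity gives a symmetry with $P=I$. The orbit of $\zeta$ has $\CD$ points, so $\Delta=1$.

Both $\|g\|$ and $\|g\|_\infty$ are at least $\nu^D$. However, $g$ can have a small value only at points where its monomials are themselves of moderate size.

\begin{lemma}\label{lem-confine}
For every unit vector $z$,
\[
\|g\|_z\le3e\sqrt n\,\min\big(1+\|g(z)\|,\ \nu^D\big).
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=\|g(z)\|$. We claim that $|\lambda z_0|^{d_i}\le1+\varepsilon$ for all $i$. In case \eqref{pair-A} this is clear, as $|z_0|\le1$. In case \eqref{pair-B}, some coordinate satisfies $|\nu z_j|\le1$, and then either $j=0$ or $|\lambda z_0|^D\le1+|g_j(z)|$. It follows that $|\nu z_i|^{d_i}\le1+2\varepsilon$ for all $i\ge1$.

If $|w_j|=r$ for all $j$, then $|\nu w_i|$ and $|\lambda w_0|$ are at most $1/D$. So
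\[
|g_i(z+w)|\le e\max\big(1,|\nu z_i|^{d_i}\big)+e\max\big(1,|\lambda z_0|^{d_i}\big).
\]
This is at most $e(2+3\varepsilon)$, and also at most $2e\nu^D$. Now apply \eqref{eq-parseval}.
\end{proof}

From now until the end of Section~\ref{sec-5}, let
\[
W=\sqrt n+\|f\|_\infty,\qquad\phi(t)=\min\Big(\frac1{1-t},\ \nu^D\Big).
\]

\begin{lemma}\label{lem-omega}
At every regular zero $z$ of $F_t$, $0\le t\le1$,
\[
\omega(F_t,z;f-g)\le CA\,\phi(t)\Big(1+(1+nt^2)\,W^2\,\eta(F_t,z)^2\Big).
\]
\end{lemma}

\begin{proof}
Since $F_t(z)=0$, we have $(1-t)\|g(z)\|=t\|f(z)\|\le tW$. Lemma~\ref{lem-confine} gives
\[
(1-t)\|g\|_z\le3e(1+t\sqrt n)W,\qquad\|g\|_z\le3eW\nu^D ,
\]
and Lemma~\ref{lem-norm}(3) gives $\|f\|_z\le eW$. With $V=4e(1+t\sqrt n)W$, we obtain $\|F_t\|_z\le V$ and $\|f-g\|_z\le V\phi(t)$. Thus
\[
\omega\le A\phi(t)(1+\eta V)\eta V\le2A\phi(t)(1+\eta^2V^2).\qedhere
\]
\end{proof}

Proposition~\ref{prop-one} deteriorates as $t\to0$. For small $t$ we use the following deterministic bound, which also shows that the zeros of $g$ are regular.

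\begin{lemma}\label{lem-start}
If $tDW\le1/100$, then $\eta(F_t,z)\le2\sqrt n$ at every zero $z$ of $F_t$.
\end{lemma}

\begin{proof}
We have $t\le tW\le1/200$, so $\|g(z)\|\le tW/(1-t)\le0.01$.

In case \eqref{pair-A} this gives $|\nu z_i|\le1.01$ for $i\ge1$. Hence $|z_0|^2\ge1-1.03/D$, and $|z_0|^D\ge0.48$ by Bernoulli's inequality. In case \eqref{pair-B}, some coordinate satisfies $|\nu z_j|\ge1$, so $|\lambda z_0|^D\ge0.99$. In both cases $|\nu z_i|^{d_i}\ge0.47$ for all $i\ge1$, and
\[
|\partial_ig_i(z)|=d_i\nu\,|\nu z_i|^{d_i-1}\ge0.47\sqrt2>0.6 .
\]

The last $n$ columns of $\dd g(z)$ form a diagonal matrix, so the $n$ singular values of $\dd g(z)$ are at least $0.6$. By Lemma~\ref{lem-sup} of the appendix, $t\|\dd f(z)\|\le etDW\le0.03$. The singular values of $\dd F_t(z)$ are therefore at least $1/2$. By Euler's identity $\dd F_t(z)z=0$, so they are also the singular values of $J(F_t,z)$.
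\end{proof}

\section{Proof of Theorem~\ref{th-1}}\label{sec-5}

We run the algorithm \eqref{algorithm} with $r=1/(D\nu)$. Its correctness and the cost of a step are given by Proposition~\ref{prop-steps}. Put $\eta_t=\eta(F_t,\zeta_t)$. By Lemma~\ref{lem-omega},
\begin{equation}\label{eq-K}
K\le1+CA\int_0^1\phi(t)\Big(1+(1+nt^2)W^2\eta_t^2\Big)\,dt .
\end{equation}

Let $m=\sqrt{n\log D}$. By Lemma~\ref{lem-sup}, $\E\,W^p\le Cm^p$ for $p\le4$. Since $\Delta=1$, Proposition~\ref{prop-one} gives
\[
\E[W^2\eta_t^2]\le C\sigma m^2t^{-2},\qquad\E[W^4\eta_t^2]\le C\sigma m^4t^{-2}.
\]
Lemma~\ref{lem-start} implies that $\eta_t^2\le4n+(100\,tDW)^2\eta_t^2$. We multiply this by $W^2$, and use the second estimate and $n\le\sigma D$, to get $\E[W^2\eta_t^2]\le C\sigma D^2m^4$. Altogether,
\[
\E[W^2\eta_t^2]\le C\sigma m^2\min\big(t^{-2},D^2m^2\big).
\]

Now $\int_0^1\phi=1+D\log\nu\le CD\log(nD)$. Splitting the interval at $t=1/2$,
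\[
\int_0^1\phi(t)\min\big(t^{-2},D^2m^2\big)\,dt\le4Dm+4\int_0^1\phi .
\]
For the term containing $nt^2$ we bound the minimum by $t^{-2}$. Taking expectations in \eqref{eq-K} yields
\[
\E\,K\le CA\sigma m^2\big(Dm+nD\log(nD)\big)\le CA\,\sigma D\,n^2\log^2(nD).
\]
In case \eqref{pair-A}, $A=80(n+1)D^3$ and $\sigma\le n$. In case \eqref{pair-B}, $A=80(n+1)D^2$ and $\sigma D=n$. These are the two bounds of the theorem.\qed

\begin{remark}
The same bounds hold for an input which is uniformly distributed on a sphere of $\CH$ centered at the origin, after rescaling it to norm $\sqrt N$. Indeed, multiplying $f$ by a number in $[1/2,2]$ reparametrizes the path and changes $t$, $1-t$, $dt$, $W$ and $\eta_t$ by bounded factors. So it changes the right-hand side of \eqref{eq-K} by a bounded factor. The norm of a Gaussian $f$ is independent of its direction, and lies in $[\sqrt N/2,2\sqrt N]$ with probability bounded away from zero.
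\end{remark}

\section{The condition metric}\label{sec-6}

We turn to Theorem~\ref{th-2}. The condition number involves the Weyl norm, so we now need a system which is small on the whole sphere and still has a zero with a very large orbit.

\subsection{Condition length and defect}

The next proposition adapts an argument of \cite{BC,ABBCS}. It makes no assumption on the zeros of $g$ outside the orbit, which may be singular.

\begin{proposition}\label{prop-length}
For every starting pair $(g,\zeta)$ of defect $\Delta$,
\[
\CL(g,\zeta)\le Cn^2D^3N\,\Delta\,\big(1+\|g\|\,\eta(g,\zeta)\big)^2 .
\]
\end{proposition}

\begin{proof}
Both sides are unchanged when $g$ is multiplied by a positive number, so we assume $\|g\|=1$. Parametrize the path by $F=g+\tau f$, $0\le\tau<\infty$, and let $\eta_\tau$ be the value of $\eta$ at the continued zero. The speed of $F$ in $\P(\CH)$ is
\[
\|F\wedge f\|/\|F\|^2=\|g\wedge f\|/\|F\|^2\le\|f\|/\|F\|^2 .
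\]
It is classical that $\mu\ge1$ and that the speed of the zero is at most $\mu$ times the speed of $F$ (see \cite[Section 3]{survey}). As $\mu\le\sqrt D\,\|F\|\,\eta_\tau$, we get
\begin{equation}\label{eq-L}
L_\kappa\le\sqrt2\,D\int_0^\infty\|f\|\,\eta_\tau^2\,d\tau .
\end{equation}

Take $r=1/(D\sqrt{n+1})$, so that $A=80(n+1)D^2$, and put $Q=200e^2A(1+\eta_0)^2$. By Lemma~\ref{lem-norm}(3), $200\,\omega(g,\zeta;f)\le Q\|f\|$. Lemma~\ref{lem-step} then gives $\eta_\tau\le\frac54\eta_0$ as long as $\tau Q\|f\|\le1$. This range contributes at most $2\eta_0^2/Q\le1$ to the integral in \eqref{eq-L}.

In the remaining range the integrand is at most $W\eta_\tau^2$ and at most $\tau^2Q^2W^3\eta_\tau^2$, where now $W=1+\|f\|$. Since $\E\,W^p\le CN^{p/2}$ for $p\le4$, Proposition~\ref{prop-one} bounds the expected contribution of this range by
\[
C\Delta n\sqrt N\int_0^\infty\min\big(\tau^{-2},Q^2N\big)\,d\tau=2C\Delta nQN.\qedhere
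\]
\end{proof}

\subsection{Systems of elementary symmetric functions}

For $I\subset\{1,\dots,n\}$, let $E_k(I)$ be the coefficient of $T^k$ in $\prod_{j\in I}(1-x_jT)$. Put
\[
y=x_0/\sqrt D,\qquad R=\sqrt{n+D},\qquad B=\binom{n+D}{n}\le N .
\]
We partition $\{1,\dots,n\}$ into blocks. For each block $I$ we define equations $G_i$ and coordinates $\xi_i$, $i\in I$, in one of the two following ways.

\begin{itemize}
\item A {\bf block of the first kind} is a set $I=\{i_1,\dots,i_q\}$ such that $d_i\ge q$ for all $i\in I$. We put
\[
G_{i_k}=E_k(I)\,y^{d_{i_k}-k}\quad(k<q),\qquad G_{i_q}=E_q(I)\,y^{d_{i_q}-q}+y^{d_{i_q}} .
\]
The $\xi_i$, $i\in I$, are the $q$-th roots of unity.

\item A {\bf block of the second kind} is a set $I$ of $ad$ indices, where $a\ge2$ is an integer and $d_i=d$ for all $i\in I$. We put
\[
G_i=E_d(I\setminus\{i\})+(a-1)\,y^d\qquad(i\in I).
\]
The $\xi_i$, $i\in I$, are the $d$-th roots of unity, each taken $a$ times.
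\end{itemize}
Finally let $\xi_0=\sqrt D$, so that $y=1$ at $\xi$ and $\|\xi\|=R$. The starting pair is
\[
g(x)=G(Rx),\qquad\zeta=\xi/R .
\]

\begin{lemma}\label{lem-jac}
The point $\zeta$ is a regular zero of $g$, and $\eta(g,\zeta)\le1$.
\end{lemma}

\begin{proof}
The matrix $(\partial_jG_i(\xi))_{1\le i,j\le n}$ is block diagonal. We show that in each block the equations vanish at $\xi$ and the singular values are at least $1$. We write $[T^k]$ for the coefficient of $T^k$.

In a block of the first kind, $\prod_{j\in I}(1-\xi_jT)=1-T^q$. So the equations vanish, and
\[
\partial_jG_{i_k}(\xi)=-[T^{k-1}]\,\frac{1-T^q}{1-\xi_jT}=-\xi_j^{k-1}.
\]
This is a Fourier matrix, whose singular values are all equal to $\sqrt q$.

In a block of the second kind, $\prod_{j\in I}(1-\xi_jT)=(1-T^d)^a$. So
\[
G_i(\xi)=[T^d]\,\frac{(1-T^d)^a}{1-\xi_iT}+a-1=(\xi_i^d-a)+a-1=0 .
\]
We have $\partial_iG_i=0$, and for $j\in I\setminus\{i\}$,
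\[
\partial_jG_i(\xi)=-[T^{d-1}]\,\frac{(1-T^d)^a}{(1-\xi_iT)(1-\xi_jT)}=-\sum_{k=0}^{d-1}\xi_i^k\xi_j^{d-1-k}.
\]
This is $-d\,\xi_i^{d-1}$ if $\xi_j=\xi_i$, and $0$ otherwise. After grouping equal coordinates, the block splits into $d$ matrices of size $a$. Each of them is $\mathbf 1\mathbf 1^T-\mathrm{Id}$ multiplied by a scalar of modulus $d$, where $\mathbf 1$ is the vector of ones. The singular values are $d$ and $d(a-1)$.

It follows that the $n$ singular values of $\dd g(\zeta)=R\,\dd G(\xi)$ are at least $R$. As $\dd g(\zeta)\zeta=0$, they are those of $J(g,\zeta)$. Thus $\eta(g,\zeta)\le\sqrt n/R\le1$.
\end{proof}

\begin{lemma}\label{lem-weyl}
We have $\|g\|^2\le2nB^3$.
\end{lemma}

\begin{proof}
Let $1\le k\le d\le D$ and $k\le n$. A product of $k$ distinct variables among $x_1,\dots,x_n$ with $y^{d-k}$ has squared norm $D^{k-d}(d-k)!/d!\le D^{k-d}/k!$. Therefore
\[
R^{2d}\,\|E_k(I)\,y^{d-k}\|^2\le\binom nk\cdot\frac{D^k}{k!}\cdot\Big(1+\frac nD\Big)^d .
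\]
The three factors are bounded respectively by $\binom{n+k}{k}$, by $\binom{D+k}{k}$ and by $\prod_{j=1}^D(1+n/j)$, hence each by $B$. Likewise $R^{2d}\|y^d\|^2\le B$. The two terms of an equation are orthogonal, and $a-1\le n\le B$. Thus $\|g_i\|^2\le B^3+n^2B\le2B^3$.
\end{proof}

\begin{lemma}\label{lem-defect}
The defect of $(g,\zeta)$ is at most a product of one factor per block. The factor is $\prod_{i\in I}d_i/q!\le B$ for a block of the first kind, and $B$ for a block of the second kind.
\end{lemma}

\begin{proof}
A permutation of the variables within a block fixes the equations of the other blocks. It fixes those of the block if it is of the first kind. If it is of the second kind, it permutes them, and they have equal degrees. In both cases it gives a symmetry of $g$. Since $\xi_0\ne0$, different rearrangements of $\xi$ are different points of $\P^n$.

A block of the first kind has $q!$ rearrangements, and $\prod_{i\in I}d_i/q!\le D^q/q!\le B$.

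A block of the second kind has $(ad)!/(a!)^d$ rearrangements. This is the largest of the multinomial coefficients with $d$ parts and total $ad$. There are $\binom{ad+d-1}{d-1}\le B$ of them, and their sum is $d^{ad}=\prod_{i\in I}d_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-2}}

By Proposition~\ref{prop-length} and Lemmas~\ref{lem-jac} and~\ref{lem-weyl}, every partition into blocks gives
\begin{equation}\label{eq-final}
\CL(g,\zeta)\le Cn^3D^3N^4\Delta .
\end{equation}
We describe two partitions.

In the first one, each degree $d$ is treated separately. Let $n_d$ be the number of equations of that degree. If $n_d\ge2d$, we form one block of the second kind with $a=\lfloor n_d/d\rfloor$. The remaining indices, if any, are fewer than $d$ and form a block of the first kind. If $n_d<2d$, we form at most two blocks of the first kind, each of size at most $d$. There are at most $2s$ blocks in all, so $\Delta\le N^{2s}$ by Lemma~\ref{lem-defect}.

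In the second one, we order the degrees increasingly and cut $\{1,\dots,n\}$ into consecutive blocks of the first kind, of sizes $q_1,\dots,q_l$. The size of each block is the degree of its first equation, except that the last block may be shorter. For $b\le l-2$, the degrees in block $b$ are at most $q_{b+1}$, so its factor in Lemma~\ref{lem-defect} is at most $q_{b+1}^{q_b}/q_b!\le e^{q_{b+1}}$. Each of the other factors is at most $B$. Hence $\Delta\le e^nN^2$.

We take the first partition if $N^{2s-2}\le e^n$, and the second one otherwise. Then \eqref{eq-final} is the bound of the theorem. Finally $N\ge2^{\min(n,D)}$, so $e^n$ is polynomial in $N$ when $n/D$ is bounded.\qed

\section{Appendix}

The following estimates are standard; see \cite{CET} for related ones. We prove them for completeness.

\begin{lemma}\label{lem-sup}
For every $F\in\CH$ and $\|x\|\le1$ we have $\|\dd F(x)\|\le eD\|F\|_\infty$. For a Gaussian system, $\E\,\|f\|_\infty^4\le C(n\log D)^2$.
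\end{lemma}

\begin{proof}
By homogeneity, $F$ is bounded by $e\|F\|_\infty$ on the ball of radius $1+1/D$. Cauchy's estimate gives the first assertion.

The unit sphere of $\C^{n+1}$ has a $1/(2eD)$-net with at most $(12D)^{2n+2}$ points. By the first assertion, $\|f\|_\infty$ is at most twice the maximum of $\|f(z)\|$ on this net. For each unit $z$, the vector $f(z)$ is a standard Gaussian in $\C^n$, so $\E\,e^{\|f(z)\|^2/2}=2^n$. Hence
\[
\mathrm{Prob}\big(\|f\|_\infty^2>4u\big)\le\min\big(1,\ (12D)^{2n+2}\,2^n\,e^{-u/2}\big).
\]
Integrating against $u\,du$ gives the second assertion.
\end{proof}

\end{document}
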